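# Nonlinear Landau damping for the Alber equation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Athanassoulis, Athanassoulis, Ptashnyk and Sapsis proved Landau damping for the linearised Alber equation around stable, compactly supported Schwartz spectra. We prove it for the full one-dimensional equation, focusing or defocusing, and for a class of spectra that includes the stable JONSWAP spectra. Small localised inhomogeneities scatter with a logarithmic phase correction, and their density decays at the sharp rate $1/t$ with an explicit profile. For localised data of arbitrary size, these conclusions hold if and only if one analytic function, computed from the datum, has no zeros in a closed half-plane. We also prove global well-posedness in $H^1$, with no smallness or stability assumption. The main tool is an exact change of unknown that removes the background and preserves the density.

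## 1 Introduction

The Alber equation [1],

$$
\partial_tw+2\pi pk\,\partial_xw=iq\iint e^{-2\pi i\lambda y}\Big[n\big(x+\tfrac y2,t\big)-n\big(x-\tfrac y2,t\big)\Big]\big(P(k-\lambda)+\epsilon w(x,k-\lambda,t)\big)\,dy\,d\lambda, \tag{1.1}
$$

with $n=\int w\,dk$, is obtained from the cubic NLS equation by a Gaussian closure. It governs an inhomogeneity $w$ on top of a homogeneous sea state with power spectrum $P$. Our signs are those of Theorem 3.4 and Appendix B of [2]. The basic question is whether inhomogeneities disperse when $P$ satisfies a Penrose stability condition.

The main theorem of [2] answers this for the linearisation $\epsilon=0$. If $P$ is a stable, compactly supported Schwartz function and $w_0$ is Schwartz, then $\partial_xn\in L^2_{x,t}$ and $w$ scatters.

For the nonlinear equation in one dimension, the closest result we know is on the torus. Athanassoulis [3] proves global existence there for non-negative trace-class data (see also [4]), and controls perturbations of size $\varepsilon$ of a stable background up to times of order $\varepsilon^{-1/5}$. Nonlinear asymptotic stability is known in higher dimensions, where the problem is short range. We mention Lewin and Sabin [5] for $d=2$ with regular interactions, Collot and de Suzzoni [6] for random fields, and Borie, Hadama and Sabin [7] for $d\ge3$, including the $\delta$ interaction. Long-range scattering for density matrices has been proved near the vacuum, for instance in [8]. We are not aware of an earlier nonlinear damping theorem for (1.1) on the line with $P\neq0$.

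Our proof uses integrability, and several of its ingredients are classical.

- The Lax operator below is a scalar form of Manakov's [9]; compare Zakharov's treatment of the Benney equations [10]. Conformal maps like our $a$ occur in that theory [11].
- Dressing by Volterra operators is due to Zakharov and Shabat [12].
- The phase correction argument of Section 6.2 follows Hayashi and Naumkin [13].
- For the scalar NLS equation with zero background, large-data asymptotics in terms of the transmission coefficient are known; see Deift and Zhou [14].

The new steps are the removal of a stable background (Section 5), a logarithmic weighted bound that needs no smallness (Section 6.1), and the converse (Section 7).

Section 2 sets up the problem and Section 3 states the results. The proofs occupy Sections 4–8, and Section 9 returns to ocean waves.

## 2 Mathematical preliminaries

### 2.1 Definitions and notations

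Throughout, $q\ne0$ and $p>0$; the case $p<0$ follows by complex conjugation of the kernel equation below. We fix $\nu>3/2$ and assume that

$$P\text{ is real-valued},\qquad P,\ kP\in H^{\nu+1/2}(\mathbb R).$$

We also fix exponents $\frac12<\alpha<\theta<s<\min(\frac34,\nu-1)$.

**Definition 2.1** (Stability condition, as in [2]). The spectrum $P$ is *stable* if

$$\inf_{X\in\mathbb R,\ \operatorname{Re}\omega>0}|1-\tilde h(X,\omega)|>0,\qquad \tilde h(X,\omega)=qi\int\frac{P(k+\frac X2)-P(k-\frac X2)}{\omega-4\pi^2ipkX}\,dk .$$

Operators on $L^2(\mathbb R)$ are identified with their kernels. The operator norm is $\|\cdot\|$, and $\|\cdot\|_2$ is the $L^2$ or Hilbert–Schmidt norm. We write

$$\rho[K](x)=K(x,x),\qquad K_+=1_{x>y}K,\qquad D=-i\partial,\qquad H_0=-\partial^2,\qquad T_rf=f(\cdot-r).$$

The unitary Fourier transform is $\mathcal F$. A bounded operator is *causal* if it maps every $L^2(b,\infty)$ into itself. Causal operators form a strongly closed algebra, and they act locally on functions that are square integrable on every left half-line.

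We use three spaces.

- $\mathcal X$ has the norm $\|K\|_{H^1(\mathbb R^2)}+\|\langle(x,y)\rangle^\nu K\|_2$.
- $\mathcal Y$ consists of kernels supported in $x\ge y$, with the norm $\|\langle x-y\rangle^sK\|_{L^1}+\|\langle x\rangle^s\langle y\rangle^sK\|_2$.
- $\mathcal C$ is the algebra of operators $c+K$, $c\in\mathbb C$, such that $|K(x,y)|\le\kappa(x-y)$ for some $\kappa\in L^1(\mathbb R_+,\langle r\rangle^sdr)$. Its norm is $|c|+\inf\int\langle r\rangle^s\kappa$.

Elements of $\mathcal C$ are causal, and by Young's inequality they are bounded on $L^2$ and on $\langle x\rangle^{-\theta}L^2$. Put

$$I(Y)(x,y)=\int_0^\infty Y(x-h,y-h)\,dh,\qquad\text{so that}\quad[\partial,I(Y)]=Y.$$

The Cauchy–Schwarz, Young and Fubini theorems give

$$\|K_+\|_{\mathcal Y}\lesssim\|K\|_{\mathcal X},\qquad \|LY\|_{\mathcal Y}+\|YL\|_{\mathcal Y}\lesssim\|L\|_{\mathcal C}\|Y\|_{\mathcal Y},\qquad\|I(Y)\|_{\mathcal C}\le\|Y\|_{\mathcal Y}. \tag{2.1}$$

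### 2.2 Reformulation of the problem and heuristics

Set

$$\Gamma(r)=-\frac qp\int P(k)e^{2\pi ikr}dk,\qquad Q(t,x,y)=-\frac{\epsilon q}p\int w\Big(\frac{x+y}2,k,\frac{2t}p\Big)e^{2\pi ik(x-y)}dk .$$

We also write $\Gamma$ for the operator with kernel $\Gamma(x-y)$. Then (1.1) becomes

$$i\partial_tQ=[H_0,Q]+[V,\Gamma+Q],\qquad V=2\rho[Q]=-\frac{2\epsilon q}{p}\,n\Big(x,\frac{2t}p\Big). \tag{2.2}$$

The assumptions on $P$ imply that $\langle r\rangle^{1+s}(|\Gamma|+|\Gamma'|)\in L^1$. The condition $Q\in\mathcal X$ means that $w$, $\partial_xw$, $kw$, $|x|^\nu w$ and $|\partial_k|^\nu w$ lie in $L^2$.

A *solution* on $[0,T]$ is a Hermitian $Q\in C([0,T];H^1(\mathbb R^2))$ with $V\in L^2(0,T;H^1)$ that satisfies the Duhamel form of (2.2). Let $U(t)$ be the unitary propagator of $H_0+V(t)$; it preserves $H^1$. With $\gamma=\Gamma+Q$ we have $\gamma(t)=U(t)\gamma(0)U(t)^*$.

The Lax operator is

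$$\mathcal A=\partial-\gamma_+=a(\partial)-Q_+,\qquad a(\omega)=\omega-\int_0^\infty\Gamma(r)e^{-\omega r}dr\quad(\operatorname{Re}\omega\ge0).$$

It satisfies $\mathcal A+\mathcal A^*=-\gamma$. Define

$$\mathcal DK=K+\iint_{u,v>0}\Gamma(u+v)\,T_uKT_v\,du\,dv .$$

Since $T_rK-KT_r=-\int_0^rT_u[\partial,K]T_{r-u}\,du$, we have

$$[a(\partial),K]=\mathcal D[\partial,K]. \tag{2.3}$$

Thus $S_0=1+I(Y)$ satisfies $\mathcal A(0)S_0=S_0a(\partial)$ as soon as

$$\mathcal DY=Q_{0,+}\big(1+I(Y)\big). \tag{2.4}$$

For stable $P$ and $Q_0\in\mathcal X$, Lemma 5.1 shows that this linear equation has a unique solution $Y\in\mathcal Y$.

**Definition 2.2** (Jost function). The *Jost function* of $Q_0$ is

$$\tau(\omega)=1+\iint Y(x,y)e^{-\omega(x-y)}\,dx\,dy,\qquad\operatorname{Re}\omega\ge0 .$$

The datum $Q_0$ is *regular* if $\tau$ has no zeros in this closed half-plane.

The idea of the proof is that stability makes $a$ one-to-one. For regular data $a^{-1}(\mathcal A)$ then makes sense, and it is the Lax operator of a solution with zero background.

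## 3 Main results

**Theorem 3.1** (Global well-posedness). *Let $P$ be stable or not. For every Hermitian $Q_0\in H^1(\mathbb R^2)$, equation (2.2) has a unique global solution. It depends real-analytically on $Q_0$, and $\|Q(t)\|_{H^1}\le Ce^{Ct}$ with $C=C(\Gamma,\|Q_0\|_{H^1})$.*

This is proved in Section 4.

**Theorem 3.2** (Nonlinear Landau damping). *Let $P$ be stable, and let $Q_0\in\mathcal X$ be Hermitian and regular, of any size $\delta=\|Q_0\|_{\mathcal X}$. Put*

$$W_\infty(\xi)=\tfrac1\pi\log|\tau(i\xi)|,\qquad\mathcal U(t)=e^{-itD^2-iW_\infty(D)\log t}.$$

*There are $c,C>0$ and $Q_\infty\in L^2(\mathbb R^2)$ such that*

$$\sup_{t\ge0}\|Q(t)\|_{H^1}+\|\partial_xV\|_{L^2((0,\infty)\times\mathbb R)}\le C\delta, \tag{3.1}$$

$$\|V(t)\|_\infty\le\frac{C\delta}t,\qquad\sup_x\|Q(t,x,\cdot)\|_2\le\frac{C\delta}{\sqrt t}\qquad(t\ge1), \tag{3.2}$$

$$\|tV(t,2t\,\cdot)-W_\infty\|_{H^\alpha}\le C\delta t^{-c}\qquad(t\ge1), \tag{3.3}$$

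$$\lim_{t\to\infty}\|Q(t)-\mathcal U(t)Q_\infty\,\mathcal U(t)^*\|_2=0 . \tag{3.4}$$

*Moreover, there is $\delta_0>0$, depending only on $\Gamma$ and the exponents, such that all Hermitian data with $\delta\le\delta_0$ are regular. For these data $C$ is independent of $Q_0$.*

The proof is in Section 6. The next theorem shows that regularity is exactly the right hypothesis.

**Theorem 3.3** (Necessity of regularity). *Let $P$ be stable and let $Q_0\in\mathcal X$ be Hermitian.*

*(i) If $tV(t,2t\,\cdot)$ converges in $L^2(\mathbb R)$ to a function $W_*$, then*

$$\tau(\omega)=\exp\int\frac{W_*(\xi)}{\omega-i\xi}\,d\xi\qquad(\operatorname{Re}\omega>0). \tag{3.5}$$

*If $W_*$ is also bounded, then $Q_0$ is regular. Hence $tV(t,2t\,\cdot)$ converges in $L^2\cap L^\infty$ if and only if $Q_0$ is regular.*

*(ii) If $\tau$ has a zero with $\operatorname{Re}\omega>0$, the inhomogeneity does not disperse:*

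$$\inf_{t\ge0}\ \sup_x\|Q(t,x,\cdot)\|_2>0 .$$

This is proved in Section 7.

**Theorem 3.4** (Equivalent formulations of the stability condition). *Let $\Delta(\omega,\omega')=\frac{a(\omega)-a(\omega')}{\omega-\omega'}$, with $\Delta(\omega,\omega)=a'(\omega)$. The following are equivalent.*

*(A) $P$ is stable.*

*(B) The curve $\mathbb R\ni\xi\mapsto a(i\xi)$ is injective and has nowhere vanishing derivative.*

*(C) $\Delta(\omega,\omega')\neq0$ whenever $\operatorname{Re}\omega\ge0$ and $\operatorname{Re}\omega'\ge0$.*

*In that case $\mathcal D$ is invertible on $\mathcal Y$, and*

$$\mathcal D^{-1}K=K+\iint_{u,v>0}e(u,v)\,T_uKT_v\,du\,dv\qquad\text{with }e\in L^1. \tag{3.6}$$

The proof, in Section 8, does not use the other sections.

**Remark 3.5** (Sharpness). By (3.3) and (3.5), the rate $1/t$ is attained unless $\tau\equiv1$. For small data, (2.4) gives

$$a'(\omega)(\tau(\omega)-1)=\iint Q_{0,+}e^{-\omega(x-y)}dx\,dy+O(\delta^2).$$

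So the rate is attained by all small nonzero multiples of any datum with $\int w_0\,dx\not\equiv0$.

**Remark 3.6** (What is not proved). The convergence (3.4) is in $L^2_{x,k}$, whereas the linear scattering statement of [2] is in $L^\infty_{x,k}$. For data that are not regular we prove global existence and Theorem 3.3, but we do not give their long-time asymptotics.

## 4 Global strong solutions

### 4.1 Local theory and the Lax identity

The trace theorem gives $\|\rho[K]\|_2\lesssim\|K\|_{H^1}$. We also need the one-dimensional case of a smoothing estimate for densities (cf. [15]):

$$\big\|\rho[e^{-itH_0}Ke^{itH_0}]\big\|_{L^2_t\dot H^{1/2}_x}\lesssim\|K\|_2. \tag{4.1}$$

Indeed, the Fourier transform of this density is a constant times $\int(\mathcal FK\mathcal F^{-1})(\eta+X,\eta)e^{-it(X^2+2X\eta)}d\eta$. Plancherel's theorem in $t$ gains a factor $|X|^{-1}$ in the squared norm.

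Apply (4.1) to $[\partial,K]$, whose density is $\partial\rho[K]$. On time intervals of length at most one, solutions of $i\partial_tK=[H_0,K]+G$ then satisfy

$$\|K\|_{L^\infty H^1}+\|\rho[K]\|_{L^2H^1}\lesssim\|K(0)\|_{H^1}+\|G\|_{L^1H^1}.$$

Since $H^1(\mathbb R^2)\subset L^\infty_xL^2_y$, we also have

$$\|[V,\Gamma+Q]\|_{H^1}\lesssim\|V\|_{H^1}\big(\|\Gamma\|_{H^1}+\|Q\|_{H^1}\big).$$

Integration over $[0,T]$ gains $T^{1/2}$. The contraction principle therefore gives a unique local solution, of size $O(\|Q_0\|_{H^1})$, on an interval depending only on a bound for $\|Q_0\|_{H^1}$. The contraction is polynomial, so the solution is real-analytic in $Q_0$. The same estimates solve the linear equation with $V\in L^2H^1$ prescribed.

**Lemma 4.1** (Lax identity). *Every solution satisfies $\mathcal A(t)U(t)=U(t)\mathcal A(0)$ on $H^1$.*

**Proof.** First take smooth, rapidly decaying $V,\Gamma,Q_0$, and solve the linear equation with this prescribed $V$. The operator $[H_0,\cdot]$ acts on kernels as $-(\partial_x+\partial_y)(\partial_x-\partial_y)$. Therefore

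$$i\partial_t\gamma_+-[H_0+V,\gamma_+]=2\,\partial_x\rho[Q],$$

where the right side is a multiplication operator. Also $[H_0+V,\partial]=-\partial_xV$. It follows that

$$U(t)^*\mathcal A(t)U(t)-\mathcal A(0)=-i\int_0^tU^*\,\partial_x\big(V-2\rho[Q]\big)\,U\,dt'.$$

Now approximate the given $V$ in $L^2H^1$, $\Gamma$ in $H^1\cap L^1$, and $Q_0$ in $H^1$. Then $Q$ converges in $C_tH^1$, and $U$ converges as an operator on $H^1$. The identity passes to the limit as an identity of forms on $H^1$, and its right side vanishes. ∎

### 4.2 Proof of Theorem 3.1

It remains to prove an a priori bound. By Lemma 4.1, the self-adjoint operator $M=(\mathcal A-\mathcal A^*)/2i$ evolves by conjugation with $U$, as does $\gamma$. In particular $\|Q(t)\|\le C$.

Put $M_0=b(D)$, where $b(\xi)=\operatorname{Im}a(i\xi)$, and write $\Gamma=g(D)$. Then $\|M-M_0\|_2\le\|Q\|_2$. The function $b-\xi$ is bounded, and $b'\to1$ at infinity. Both $g$ and $\xi g$ are bounded and Lipschitz.

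Choose a Lipschitz function $\phi$ that vanishes on a sufficiently large interval and equals the identity near infinity. Since $b$ is bi-Lipschitz near infinity, there is a Lipschitz function $\psi$ with $\psi\circ b=(\phi\circ b)g$. Thus

$$\phi(M)\gamma-\psi(M)=\phi(M)Q+\big(\phi(M)-\phi(M_0)\big)\Gamma-\big(\psi(M)-\psi(M_0)\big).$$

The Hilbert–Schmidt norm of the left side is conserved. It is finite at $t=0$ by Lemma A.1, and the same lemma then gives $\|\phi(M)Q\|_2\le C(1+\|Q\|_2)$. Since $\|(M-M_0)Q\|_2\le\|Q\|_2\|Q\|$ and $Q$ is Hermitian, we obtain

$$\|Q\|_{H^1}\le C(1+\|Q\|_2).$$

Finally,

$$\partial_t(U^*QU)=-iU^*[V,\Gamma]U, \tag{4.2}$$

and $\|[V,\Gamma]\|_2\lesssim\|V\|_2\lesssim\|Q\|_{H^1}$. Gronwall's inequality completes the proof. ∎

## 5 Removing the background

In Sections 5–7, $P$ is stable and $Q_0\in\mathcal X$ is Hermitian.

### 5.1 The dressing operator

**Lemma 5.1** (Solvability). *Equation (2.4) has a unique solution $Y\in\mathcal Y$. It satisfies $\|Y\|_{\mathcal Y}\le C\delta$, with $C$ bounded for bounded $\delta$. If $Q_0$ is replaced by $\lambda Q_0$, then $Y$ is analytic in $\lambda$.*

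**Proof.** The equation is $Y=\mathcal D^{-1}Q_{0,+}+\mathcal KY$, where $\mathcal KY=\mathcal D^{-1}(Q_{0,+}I(Y))$. The operator $\mathcal K$ is bounded on $\mathcal Y$ by (2.1). By (3.6), $(\mathcal KY)(x,\cdot)$ depends only on $Y(x',\cdot)$ for $x'\le x$.

Split $\mathbb R$ into finitely many intervals $J$ on which $\|1_JQ_{0,+}\|_{\mathcal Y}$ is small. Their number is controlled by $\delta$. For this decomposition of the first variable, $\mathcal K$ is block triangular. Its diagonal blocks

$$Y\mapsto1_J\mathcal D^{-1}\big(1_JQ_{0,+}I(1_JY)\big)$$

have norm at most $1/2$. Hence $1-\mathcal K$ is invertible. The argument applies to $1-\lambda\mathcal K$ for every complex $\lambda$, which gives the analyticity. ∎

In particular, for small $\delta$ we have $|\tau-1|\le\frac12$ and $\|S_0-1\|_{\mathcal C}\le\frac12$. For every $\delta$, dominated convergence gives the strong limits

$$T_hS_0T_{-h}\to1,\qquad T_{-h}S_0T_h\to\tau(\partial)\qquad(h\to+\infty). \tag{5.1}$$

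**Lemma 5.2** (Invertibility). *If $Q_0$ is regular, then $S_0$ is invertible in $\mathcal C$.*

**Proof.** The map $K(x,y)\mapsto K(-y,-x)$ reverses products, preserves $\mathcal Y$ and $\mathcal C$, and fixes $\partial$ and $a(\partial)$. Apply Lemma 5.1 to the reflected datum and reflect back. This gives $S^\sharp\in\mathcal C$ with

$$S^\sharp\mathcal A(0)=a(\partial)S^\sharp,\qquad[\partial,S^\sharp]\in\mathcal Y,\qquad T_{-h}S^\sharp T_h\to1\quad(h\to+\infty).$$

The product $S^\sharp S_0$ commutes with $a(\partial)$. By (2.3) and the injectivity of $\mathcal D$, it commutes with $\partial$, and hence with translations. So $S^\sharp S_0=\tau(\partial)$ by (5.1).

By Lemma A.4, $\tau(\partial)$ is invertible in $\mathcal C$. Thus $\tau(\partial)^{-1}S^\sharp$ is a left inverse of $S_0$.

Write $S_0\tau(\partial)^{-1}S^\sharp=1+K$, with $K$ dominated by $\kappa$. This operator is idempotent, so $K=-K^2$, and $K$ is dominated by every convolution power of $\kappa$. Since $\int\kappa(r)e^{-Rr}dr<1$ for large $R$, we conclude that $K=0$. ∎

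From here to the end of Section 6, $Q_0$ is regular. Implicit constants may depend on upper bounds for $\delta$ and $\|S_0^{-1}\|_{\mathcal C}$. They are therefore uniform for small data.

### 5.2 The equivalent problem with zero background

**Lemma 5.3.** *Let $Z$ be Hilbert–Schmidt, let $\mathcal B=\partial-Z_+$, and suppose that $\sup_{r\ge0}\|e^{-r\mathcal B}\|\le\Lambda$. Then*

$$E[Z]=\int_0^\infty\Gamma(r)\big(e^{-r\mathcal B}-T_r\big)dr$$

*satisfies $\|E[Z]\|_{H^1}\lesssim\Lambda\|Z\|_2$ and $\rho[E[Z]]=0$. If $Z$ is Hermitian, then $E[Z]$ and its adjoint have $L^\infty_xL^2_y$ norm $\lesssim\Lambda\|Z\|_{L^\infty_xL^2_y}$.*

**Proof.** By Duhamel's formula, $E_r=e^{-r\mathcal B}-T_r$ satisfies

$$E_r=\int_0^rT_{r-u}Z_+e^{-u\mathcal B}du=\int_0^re^{-u\mathcal B}Z_+T_{r-u}\,du .$$

Since $r\Gamma\in L^1$, this gives the bounds in $L^2$ and in $L^\infty_xL^2_y$. Iterating the formula shows that $E_r$ is causal.

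Next, $\partial_rE_r=-\partial E_r+Z_+e^{-r\mathcal B}$. Integration by parts gives

$$\partial\,E[Z]=\int_0^\infty\big(\Gamma(r)Z_+e^{-r\mathcal B}+\Gamma'(r)E_r\big)dr,$$

which has Hilbert–Schmidt norm $\lesssim\Lambda\|Z\|_2$. The identity $\partial_rE_r=-E_r\partial+e^{-r\mathcal B}Z_+$ handles $E[Z]\,\partial$ in the same way. So $E[Z]\in H^1(\mathbb R^2)$. It vanishes on $\{x<y\}$, and hence its trace on the diagonal is zero. ∎

Let $Z_0$ be the Hermitian kernel with $Z_{0,+}=YS_0^{-1}$. By (2.1), $\|Z_{0,+}\|_{\mathcal Y}\lesssim\delta$.

**Proposition 5.4** (Removal of the background). *We have $\|Z_0\|_{H^1}\lesssim\delta$. Let $Z(t)$ be the solution of (2.2) with $\Gamma=0$ and datum $Z_0$. Then the solution with background $\Gamma$ and datum $Q_0$ is*

$$Q(t)=Z(t)+E[Z(t)]+E[Z(t)]^*. \tag{5.2}$$

*The two solutions have the same potential $V$. Their common propagator $U(t)$ is bounded on $H^1$ uniformly in $t$, and $\|Z(t)\|_{H^1}+\|Q(t)\|_{H^1}\lesssim\delta$.*

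**Proof.** Since $[\partial,S_0]=Y$ is bounded, $S_0$ and its inverse preserve $H^1$, and

$$\mathcal B_0:=\partial-Z_{0,+}=S_0\,\partial\,S_0^{-1}.$$

So $e^{-r\mathcal B_0}=S_0T_rS_0^{-1}$ is uniformly bounded, and

$$\mathcal A(0)=S_0a(\partial)S_0^{-1}=\mathcal B_0-\int_0^\infty\Gamma(r)e^{-r\mathcal B_0}dr. \tag{5.3}$$

This says that $Q_{0,+}=Z_{0,+}+E[Z_0]$. Lemma 5.3 now gives $\|Z_0\|_{H^1}\lesssim\delta$.

The solution $Z$ is global by Theorem 3.1. Let $V=2\rho[Z]$, and let $U$ be its propagator. Lemma 4.1 gives

$$\mathcal B(t):=\partial-Z_+(t)=U(t)\mathcal B_0U(t)^*.$$

As $\|Z(t)\|_2$ is conserved, $U(t)$ is uniformly bounded on $H^1$. Hence $\|Z(t)\|_{H^1}\lesssim\delta$. Also $\|e^{-r\mathcal B(t)}\|=\|e^{-r\mathcal B_0}\|$, so Lemma 5.3 applies uniformly in $t$.

Conjugating (5.3) by $U(t)$ gives

$$U\mathcal A(0)U^*=\partial-\Gamma_+-Z_+(t)-E[Z(t)].$$

Add the adjoint of this identity. The result is that $Q(t):=U(\Gamma+Q_0)U^*-\Gamma$ is given by (5.2).

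By construction, $Q$ solves the linear equation with the prescribed potential $V$. By Lemma 5.3, $2\rho[Q]=2\rho[Z]=V$. So $Q$ solves (2.2), and uniqueness finishes the proof. ∎

We have $\|xU(t)f\|_2\le\|xf\|_2+2\int_0^t\|\partial U(t')f\|_2\,dt'$. The uniform $H^1$ bound and interpolation therefore give

$$\|\langle x\rangle^\sigma U(t)f\|_2\lesssim(1+t)^\sigma\big(\|\langle x\rangle^\sigma f\|_2+\|f\|_{H^\sigma}\big),\qquad0\le\sigma\le1. \tag{5.4}$$

**Lemma 5.5** (Propagation of causality). *The operator $S(t)=U(t)S_0e^{itH_0}$ and its inverse are causal and uniformly bounded. For every bounded interval $J$,*

$$\|1_J(S(t)-1)\|_2\lesssim(1+t)|J|^{1/2}. \tag{5.5}$$

**Proof.** Uniform boundedness is clear. Fix $t$ and write $S=S(t)$. Then $\mathcal BS=S\partial$, that is, $[\partial,S]=Z_+S$.

The operator $T_hU(t)T_{-h}$ is the propagator for the translated potential $V(\cdot-h)$. By Duhamel's formula it tends strongly to $e^{-itH_0}$ as $h\to\infty$. Together with (5.1), this gives $T_hST_{-h}\to1$ strongly. The uniformly bounded inverses also tend to $1$. Hence

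$$N_h:=e^{-h\mathcal B}T_{-h}=S\,T_hS^{-1}T_{-h}\to S,\qquad N_h^{-1}\to S^{-1}.$$

Now $N_0=1$ and $\partial_hN_h=N_h\,T_hZ_+T_{-h}$. This linear equation has a bounded causal coefficient, so $N_h^{\pm1}$ are causal. Therefore $S^{\pm1}$ are causal.

Finally, $S-T_hST_{-h}=\int_0^hT_uZ_+S\,T_{-u}\,du$. Each row of this kernel has $L^2$ norm at most

$$\int\|(Z_+S)(x,\cdot)\|_2\,dx\lesssim\|\langle x\rangle^sZ(t)\|_2=\|\langle x\rangle^sU(t)Z_0\|_2\lesssim1+t,$$

by (5.4). Letting $h\to\infty$ gives (5.5). ∎

## 6 Proof of Theorem 3.2

Put $\beta=1-\theta/s$, so that $0<\beta<1/3$. Let $F$ be the Hilbert space with squared norm $\|\langle x\rangle^\theta f\|_2^2+\|f\|_{H^\beta}^2$. We have

$$\langle\xi\rangle^\beta\langle y\rangle^\theta\le\langle\xi\rangle+\langle y\rangle^s,\qquad\langle\xi\rangle^\beta\langle\eta\rangle^\beta\le\langle\xi\rangle+\langle\eta\rangle.$$

So the bounds on $Z_0$ in $H^1$ and on $Z_{0,+}$ in $\mathcal Y$ imply

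$$\|Z_0\|_{F\otimes F}\lesssim\delta, \tag{6.1}$$

where $\otimes$ is the Hilbert tensor product.

### 6.1 A logarithmic weighted estimate

**Lemma 6.1.** *For $t\ge0$, $\ \|\langle x\rangle^\theta e^{itH_0}U(t)f\|_2\lesssim\log(2+t)\,\|f\|_F$.*

**Proof.** For $0<|h|\le1$, consider the Galilean boost

$$g_h=e^{-itH_0}e^{ihx}e^{itH_0},\qquad(g_hf)(x)=e^{i(hx-th^2)}f(x-2th).$$

Write $S=S(t)$ and $S'=g_hSg_h^{-1}$. Then $S'$ also satisfies the conclusions of Lemma 5.5. Set

$$K=S'S^{-1}-1,\qquad\widetilde K=(SS'^{-1})^*-1 .$$

The operator $K$ is causal, with $\|1_JK\|_2\lesssim(1+t)|J|^{1/2}$. The operator $\widetilde K$ is the adjoint of a causal operator.

The key point is that $S^*S=e^{-itH_0}S_0^*S_0e^{itH_0}$ evolves freely. Since $S_0\in\mathcal C$, we have $\|e^{ihx}S_0e^{-ihx}-S_0\|\lesssim|h|^s$. Therefore, uniformly in $t$,

$$\|K-\widetilde K\|=\big\|(S'^*)^{-1}\big(S'^*S'-S^*S\big)S^{-1}\big\|\lesssim|h|^s .$$

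Let $J_0=(-\infty,-L)$, and divide $[-L,L]$ into equal consecutive intervals $J_1,\dots,J_N$. With $\chi=1_{[-L,L]}$, causality gives

$$\chi K=\sum_{j>l\ge0}1_{J_j}(K-\widetilde K)1_{J_l}+\sum_{j\ge1}1_{J_j}K1_{J_j}.$$

Lemma A.2 bounds the first sum, and the second is block diagonal. Hence

$$\|\chi K\|\lesssim|h|^s\log(N+1)+(1+t)(L/N)^{1/2}.$$

Let $\varphi=U(t)f$. Since $S^{-1}\varphi=e^{-itH_0}S_0^{-1}f$, we have

$$g_h\varphi-\varphi=S'e^{-itH_0}(e^{ihx}-1)S_0^{-1}f+K\varphi .$$

We use this identity on $[-L,L]$. Outside that interval, (5.4) gives, for $L\ge4(1+t)$,

$$\|(1-\chi)(g_h\varphi-\varphi)\|_2\lesssim\big((1+t)/L\big)^\beta\|f\|_F .$$

Choose $L=4(1+t)|h|^{-1/\beta}$ and $N=\lceil L(1+t)^2h^{-2}\rceil$. We obtain

$$\|g_h\varphi-\varphi\|_2\lesssim\|(e^{ihx}-1)S_0^{-1}f\|_2+|h|^s\log\frac{2+t}{|h|}\,\|f\|_F .$$

The left side equals $\|(e^{ihx}-1)e^{itH_0}\varphi\|_2$. Square and integrate against $|h|^{-1-2\theta}dh$, using the trivial bound for $|h|>1$. The lemma follows because

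$$\int|e^{ihx}-1|^2|h|^{-1-2\theta}dh=c_\theta|x|^{2\theta},$$

$\theta<s$, and $S_0^{-1}$ is bounded on $\langle x\rangle^{-\theta}L^2$. ∎

### 6.2 Decay and the asymptotic profile

For $t\ge1$ set

$$A(t)=\mathcal Fe^{itH_0}U(t),\qquad G_t=\mathcal Fe^{ix^2/4t}\mathcal F^{-1},\qquad B(t)=G_tA(t).$$

The explicit free propagator gives

$$(U(t)f)(x)=(2it)^{-1/2}e^{ix^2/4t}\,(B(t)f)(x/2t). \tag{6.2}$$

Consequently $W(t,\xi):=tV(t,2t\xi)$ satisfies

$$W=\rho[BZ_0B^*],\qquad i\partial_tA=t^{-1}G_t^{-1}WG_tA .$$

By Lemma 6.1, $A$ and $B$ have norm $\lesssim\log(2+t)$ from $F$ to $H^\theta$. Lemma A.3 and (6.1) then give $\|W(t)\|_{H^\theta}\lesssim\delta\log^2(2+t)$.

Put $\Psi(t)=\int_1^tW(t')\,dt'/t'$. This function is real and $\theta<1$, so $\|e^{i\Psi}-1\|_{H^\theta}\lesssim\|\Psi\|_{H^\theta}\lesssim\log^3(2+t)$. Moreover,

$$\|G_t^{\pm1}-1\|_{H^\theta\to H^\alpha}\lesssim t^{-(\theta-\alpha)/2}.$$

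It follows that

$$\partial_t(e^{i\Psi}A)=-it^{-1}e^{i\Psi}\big(G_t^{-1}WG_t-W\big)A$$

has norm $\lesssim t^{-1-(\theta-\alpha)/2}\log^6(2+t)$ from $F$ to $H^\alpha$.

Fix $0<c<(\theta-\alpha)/2$. There is then a bounded operator $\Omega:F\to H^\alpha$ with

$$\|e^{i\Psi}A-\Omega\|_{F\to H^\alpha}+\|e^{i\Psi}B-\Omega\|_{F\to H^\alpha}\lesssim t^{-c}. \tag{6.3}$$

The phase cancels on the diagonal, so $W=\rho[(e^{i\Psi}B)Z_0(e^{i\Psi}B)^*]$. Thus $W_*=\rho[\Omega Z_0\Omega^*]$ satisfies

$$\|W_*\|_{H^\alpha}\lesssim\delta,\qquad\|W(t)-W_*\|_{H^\alpha}\lesssim\delta t^{-c}. \tag{6.4}$$

We now use Theorem 3.3(i), whose proof does not depend on this section. Take absolute values in (3.5) and let $\operatorname{Re}\omega\downarrow0$. Since $W_*$ is bounded and continuous, this gives $\log|\tau(i\xi)|=\pi W_*(\xi)$. So $W_*=W_\infty$, which proves (3.3) and the first bound in (3.2).

By (6.2) and (6.3), $\|U(t)\|_{F\to L^\infty}\lesssim t^{-1/2}$. Therefore

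$$\|Z(t)\|_{L^\infty_xL^2_y}\lesssim\delta t^{-1/2}. \tag{6.5}$$

The second bound in (3.2) follows from (5.2) and Lemma 5.3.

### 6.3 The space-time estimate for the force

By (6.4) and scaling,

$$\|V(t)\|_{\dot H^\alpha}\lesssim\delta t^{-1/2-\alpha}\qquad(t\ge1). \tag{6.6}$$

For $T\ge1$, let $N_\sigma=\|V\|_{L^2([T,2T];\dot H^\sigma)}$. Then $N_\alpha\lesssim\delta T^{-\alpha}$, and $N_1$ is finite by Theorem 3.1.

Apply (4.1) to the Duhamel formula for $[\partial,Z]$, starting at time $T$. With (3.2) and (6.5), this gives

$$N_{3/2}\lesssim\|Z(T)\|_{H^1}+\int_T^{2T}\Big(\|V\|_\infty\|Z\|_{H^1}+\|\partial_xV\|_2\|Z\|_{L^\infty_xL^2_y}\Big)dt\lesssim\delta+N_1 .$$

Interpolation with $\lambda=1/(3-2\alpha)$ yields

$$N_1\lesssim(\delta T^{-\alpha})^\lambda(\delta+N_1)^{1-\lambda}.$$

Hence $N_1\lesssim\delta$, and then $N_1\lesssim\delta T^{-\alpha\lambda}$. Sum over dyadic $T$, and use the local theory on $[0,1]$. Together with Proposition 5.4, this proves (3.1).

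### 6.4 Construction of the modified wave operator

By (6.6),

$$\|[V,\Gamma]\|_2^2=\int|\Gamma(r)|^2\,\|V(\cdot+r)-V\|_2^2\,dr\lesssim\|V\|_{\dot H^\alpha}^2\lesssim t^{-1-2\alpha}.$$

Since $\alpha>1/2$, equation (4.2) shows that $U^*QU$ converges in Hilbert–Schmidt norm.

By (6.4), $\Psi(t)-W_\infty\log t$ converges uniformly. So (6.3) shows that $\mathcal U(t)^*U(t)f$ converges in $L^2$ for $f\in F$, and by density for all $f\in L^2$. Hence

$$\mathcal U^*Q\,\mathcal U=(\mathcal U^*U)(U^*QU)(\mathcal U^*U)^*$$

converges in Hilbert–Schmidt norm, which is (3.4). The assertions about small data were established in Section 5.1. ∎

## 7 Proof of Theorem 3.3

The datum is no longer assumed to be regular.

### 7.1 Proof of (i)

**Causality.** The operator $S(t)=U(t)S_0e^{itH_0}$ is still causal. To see this, replace $Q_0$ by $\lambda Q_0$ with $\lambda\in\mathbb R$. By Theorem 3.1, Lemma 5.1 and the Dyson series for $U$, the operator $1_{(-\infty,b)}S(t)1_{(b,\infty)}$ is real-analytic in $\lambda$. It vanishes for small $\lambda$ by Lemma 5.5, and hence for every $\lambda$.

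**The Jost solution.** Fix $\omega>0$ and set $u(t,x)=e^{-\omega x}\big(S(t)e^{\omega\cdot}\big)(x)$. Causality and $\|S(t)\|=\|S_0\|$ give

$$\sup_{t,b}\|u(t)\|_{L^2(b,b+1)}<\infty .$$

Apply the identity $i\partial_tS=(H_0+V)S-SH_0$ to smooth truncations of $e^{\omega x}$. By causality we obtain, in distributions,

$$i\partial_tu+2\omega\partial_xu+\partial_x^2u=Vu .$$

The initial value is

$$u(0,x)=1+\int_{-\infty}^x\!\int Y(x',y)e^{-\omega(x'-y)}\,dy\,dx'. \tag{7.1}$$

It tends to $1$ at $-\infty$ and to $\tau(\omega)$ at $+\infty$.

**The scaling limit.** Along a sequence $\lambda\to\infty$, the functions $u(\lambda t,\lambda x)$ converge weakly-$*$ in $L^\infty_tL^2_{\mathrm{loc}}$. The limit $\mu$ is bounded, by the uniform local bound above.

With $W(t,\xi)=tV(t,2t\xi)$, the rescaled potential is $\lambda V(\lambda t,\lambda x)=t^{-1}W(\lambda t,x/2t)$. Its $L^2_x$ distance from $V_*=t^{-1}W_*(x/2t)$ equals $(2/t)^{1/2}\|W(\lambda t)-W_*\|_2$. By dominated convergence, it converges to $V_*$ in $L^1(0,T;L^2)$ for every $T$.

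The second derivative acquires a factor $\lambda^{-1}$ and disappears in the limit. Hence

$$i\partial_t\mu+2\omega\partial_x\mu=V_*\mu,\qquad\mu(0,\cdot)=1_{x<0}+\tau(\omega)1_{x>0},$$

where the initial value is attained weakly.

The function

$$\mu_0(t,x)=\exp\int_{-\infty}^{x/2t}\frac{W_*(\xi)}{\omega-i\xi}\,d\xi$$

solves the same equation. It is locally $H^1$ for $t>0$, and it is bounded above and below in modulus. As $t\downarrow0$, it tends pointwise to $1_{x<0}+\tau_0 1_{x>0}$, where $\tau_0$ is the right side of (3.5).

Thus $\mu/\mu_0$ is a bounded holomorphic function of $x+2i\omega t$ in the upper half-plane. Its boundary values are $1$ for $x<0$ and $\tau(\omega)/\tau_0$ for $x>0$. By the boundary uniqueness theorem it is identically $1$. This proves (3.5) for $\omega>0$, and analyticity extends it to the half-plane.

If $W_*$ is bounded, then (3.5) gives $|\tau|\ge e^{-\pi\|W_*\|_\infty}$, and by continuity this holds on the closed half-plane. So $Q_0$ is regular. The reverse implication is (3.3). ∎

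### 7.2 Proof of (ii)

**A zero gives an eigenvalue.** Suppose $\tau(\omega)=0$ with $\eta=\operatorname{Re}\omega>0$, and let $\psi=S_0e^{\omega\cdot}$. Then $\mathcal A(0)\psi=a(\omega)\psi$ locally. By (7.1), $e^{-\omega x}\psi$ is bounded, and it tends to $1$ at $-\infty$ and to $0$ at $+\infty$.

Equations (2.4) and (3.6) give

$$\psi'-\omega\psi=Ye^{\omega\cdot}=L\psi,\qquad L=\Big(1+\iint e(u,v)e^{-\omega v}T_u\,du\,dv\Big)Q_{0,+}.$$

The kernel $L$ is supported in $x\ge y$, and $\ell(x)=\int|L(x,y)|\,dy$ is integrable. Moreover,

$$\psi(x)=-\int_x^\infty e^{\omega(x-x')}(L\psi)(x')\,dx'. \tag{7.2}$$

Let $\varpi_h=\max(1,e^{\eta(x-h)})$ and $m_h=\sup|\psi|/\varpi_h$, which is finite. The weight $\varpi_h$ is nondecreasing and $e^{-\eta x}\varpi_h$ is nonincreasing. So (7.2) gives $|\psi(x)|\le m_h\varpi_h(x)\int_x^\infty\ell$.

Choose $x_0$ with $\int_{x_0}^\infty\ell\le\frac12$. Then $m_h\le\sup_{x\le x_0}|\psi|$ for every $h$, and so $\psi$ is bounded. It follows that $L\psi\in L^1$, and (7.2) gives $\psi\in L^1\cap L^\infty$.

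Therefore $\zeta=a(\omega)$ is an eigenvalue of $\mathcal A(0)$. By Theorem 3.4(C), $d=\operatorname{dist}(\zeta,a(i\mathbb R))$ is positive.

**An eigenvalue prevents dispersion.** By Lemma 4.1, $f=U(t)\psi$ satisfies $(a(\partial)-\zeta)f=Q_+(t)f$. Put

$$m(x)=\|Q(t,x,\cdot)\|_2^2,\qquad\Phi(x)=N\int_{-\infty}^xm,\qquad v=e^{-\Phi}f,$$

with $N>0$. Then

$$(a(\partial)-\zeta)v=e^{-\Phi}Q_+f-\Phi'v+(e^{-\Phi}\Gamma_+e^{\Phi}-\Gamma_+)v .$$

The left side has norm at least $d\|v\|_2$. Since $\Phi$ is nondecreasing, the last two terms have norm at most $C_\Gamma N\|m\|_\infty\|v\|_2$, where $C_\Gamma=1+\|r\Gamma\|_{L^1}$. For the first term,

$$\|e^{-\Phi}Q_+f\|_2^2\le\int e^{-2\Phi(x)}m(x)\int_{-\infty}^x|f(y)|^2dy\,dx\le\frac{\|v\|_2^2}{2N}.$$

Taking $N=2/d^2$ gives $\|m\|_\infty\ge d^3/(4C_\Gamma)$ for every $t$. ∎

**Remark 7.1** (Smallness cannot simply be dropped). Let $Q_0(x,y)=-\lambda^2\operatorname{sech}(\lambda x)\operatorname{sech}(\lambda y)$, which is a positive perturbation in the focusing case. Then $\operatorname{sech}(\lambda x)$ is an eigenfunction of $\partial-Q_{0,+}$ with the isolated eigenvalue $\lambda$. After rescaling, $\Gamma_+$ is a perturbation of relative size $O(1/\lambda)$. For large $\lambda$, the operator $\mathcal A(0)$ therefore has an eigenvalue off $a(i\mathbb R)$. By the last argument, this datum does not disperse.

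## 8 Proof of Theorem 3.4

We have

$$\Delta(\omega,\omega')=1+\iint_{u,v>0}\Gamma(u+v)e^{-\omega u-\omega'v}\,du\,dv .$$

So $\Delta$ is symmetric and continuous on the product of the closed half-planes. It is holomorphic in each variable in the interior, and it tends to $1$ at infinity.

Since $a(\omega)=\omega+\frac qp\int\frac{P(k)}{\omega-2\pi ik}dk$, a change of variables gives

$$1-\tilde h(X,2\pi pXz)=\Delta(z+i\pi X,z-i\pi X)\qquad(X>0,\ \operatorname{Re}z>0).$$

Also $\tilde h(-X,\bar\omega)=\overline{\tilde h(X,\omega)}$ and $\tilde h(0,\omega)=0$. Thus (C) implies (A). Letting $\operatorname{Re}z\downarrow0$ shows that (A) implies $\Delta\ne0$ on $i\mathbb R\times i\mathbb R$, which is (B).

Assume (B). For $\omega'\in i\mathbb R$, the winding number of $\Delta(\cdot,\omega')$ along $i\mathbb R$ is independent of $\omega'$. It vanishes for large $|\omega'|$. By the argument principle, $\Delta(\omega,\omega')\neq0$ for $\operatorname{Re}\omega\ge0$ and $\omega'\in i\mathbb R$. The winding number of $\Delta(\omega,\cdot)$ is therefore defined for all $\operatorname{Re}\omega\ge0$, and it is zero for the same reason. This gives (C).

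Finally, $\mathcal D-1$ is convolution on $\mathbb R^2$ with $\Gamma(x-y)1_{x>0>y}$. This kernel lies in $\mathcal Y$ because

$$\int_0^\infty r\langle r\rangle^s|\Gamma|\,dr+\int_0^\infty r\langle r\rangle^{4s}|\Gamma|^2\,dr<\infty .$$

Lemma A.4 and (C) give (3.6) and the invertibility of $\mathcal D$ on $\mathcal Y$. ∎

## 9 Applications

### 9.1 JONSWAP spectra

A JONSWAP spectrum, extended by zero to $k\le0$, is smooth except at its peak. There it is $C^1$, with a jump in the second derivative. At infinity it is $O(k^{-3})$, together with its derivatives. Hence $P,kP\in H^\sigma$ for every $\sigma<5/2$, and our assumptions hold with any $\nu\in(3/2,2)$.

Theorem 3.2 therefore applies to every stable JONSWAP spectrum, without truncation or smoothing. By Theorem 3.4, stability can be decided from a single plane curve, in place of the family of curves used in [2].

### 9.2 The far field of an inhomogeneity

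In the variables of (1.1), formula (3.3) reads

$$\epsilon\,n(x,t)=-\frac1{\pi qt}\log\Big|\tau\Big(\frac{ix}{pt}\Big)\Big|+O(t^{-1-c}),$$

uniformly in $x$. The leading term of the nonlinear evolution is thus obtained by solving one linear equation, (2.4), at the initial time. Theorem 3.3(ii) and Remark 7.1 show that a stable sea state can nevertheless carry a persistent inhomogeneity of finite amplitude.

## A Auxiliary lemmata

**Lemma A.1** (Lipschitz functions of operators [16]). *If $M,M_0$ are self-adjoint, $M-M_0$ is Hilbert–Schmidt, and $\phi$ is Lipschitz, then*

$$\|\phi(M)-\phi(M_0)\|_2\le\operatorname{Lip}(\phi)\,\|M-M_0\|_2 .$$

**Lemma A.2** (Triangular truncation [17]). *For mutually orthogonal projections $\Pi_0,\dots,\Pi_N$ and a bounded operator $K$,*

$$\Big\|\sum_{j>l}\Pi_jK\Pi_l\Big\|\le\lceil\log_2(N+1)\rceil\,\|K\| .$$

**Proof.** Bisect the index set repeatedly. At each level the off-diagonal blocks have mutually orthogonal domains and ranges, so their sum has norm at most $\|K\|$. ∎

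**Lemma A.3** (Products and diagonals). *For $\sigma>1/2$, the space $H^\sigma(\mathbb R)$ is an algebra and $\rho:H^\sigma\otimes H^\sigma\to H^\sigma$ is bounded. The space $\mathcal Y$ is an algebra under convolution on $\mathbb R^2$.*

**Proof.** The $L^2$ estimates follow from the Cauchy–Schwarz inequality and

$$\langle\cdot\rangle^{-2\sigma}*\langle\cdot\rangle^{-2\sigma}\lesssim\langle\cdot\rangle^{-2\sigma}.$$

For $\mathcal Y$, use this in each variable with $\sigma=s$. The $L^1$ estimate follows from $\langle r+r'\rangle^s\lesssim\langle r\rangle^s\langle r'\rangle^s$. ∎

**Lemma A.4** (Wiener's lemma). *Consider either the convolution algebra $L^1(\mathbb R_+,\langle r\rangle^sdr)$, or the subalgebra of $\mathcal Y$ supported in $\{x\ge0\ge y\}$, with coordinates $(u,v)=(x,-y)$. Let $f$ belong to it and let $\tilde f$ be its Laplace transform. If $1+\tilde f$ has no zeros on the closed right half-plane, respectively on the product of two such half-planes, then $1+f$ is invertible in the algebra with unit adjoined.*

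**Proof.** Translations into the half-line or quadrant act strongly continuously, with polynomially bounded norms. A nonzero character $\chi$ therefore satisfies $\chi(f(\cdot-z))=E(z)\chi(f)$, where $E$ is continuous, multiplicative and polynomially bounded. Hence $E$ is an exponential whose exponents have non-positive real parts.

Writing a convolution as an integral of translates gives $\chi(f)=\int fE$ for compactly supported $f$, and by density for all $f$. So the characters are evaluations of the Laplace transform, and Gelfand's theorem applies. ∎
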